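\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\IE}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\SZ}{\mathscr Z}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ball}{\mathsf B}
\newcommand{\ee}{\mathsf e}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\subjclass[2020]{Primary: 82D60; Secondary: 82B44, 60H15, 26D10.}
\keywords{Directed polymer, critical spatial correlation, stochastic heat flow, Hardy inequality, Poisson traps.}
\title[A colored stochastic heat flow in dimension three]{A colored stochastic heat flow for three-dimensional directed polymers with critical spatial correlation}
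\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a Brownian polymer in dimension $1+3$ among instantaneous Poisson traps whose radii have a power-law tail, so that the spatial covariance of the environment decays as $\kappa/|x|^2$. For sufficiently strong soft traps, we prove that the localization transition occurs exactly at the Hardy constant $\kappa=1/4$, and that the free energy is of order $-\exp(-2\pi/\sqrt{\kappa-1/4})$ above it. For these traps and for hard ones, we identify a critical window in which the diffusively rescaled partition functions converge to a new one-parameter family of stochastic heat flows on $\R^3$. The limits retain the colored noise but are not functions of it. Their two-point generator is a self-adjoint extension of $\Delta+1/(4|x|^2)$. The key estimate is a three-particle Hardy inequality at the critical two-particle constant.
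\end{abstract}
\maketitle

\section{Introduction}
A directed polymer is a random path reweighted by the impurities that it meets in a space-time random medium; see \cite{Comets} for a general account. In dimension $d\ge3$ the model typically has a localization transition at a positive disorder strength. The location of this transition, the behavior of the free energy near it, and the near-critical scaling limit are in general unknown. We determine all three for a model in $d=3$.

Let $B$ be a Brownian motion in $\R^3$, with expectation $E_x$ and semigroup $P_t$. Fix an inverse temperature $\beta\in(0,\infty]$ and set $q=1-e^{-\beta}$. Fix also a measurable $f:(0,\infty)\to[0,1]$ that vanishes near $0$ and equals $1$ near $\infty$, for instance $f=\1_{(1,\infty)}$. The environment, with law $\IP$, is a Poisson process of \emph{traps} $(t,z,r)\in\R\times\R^3\times(0,\infty)$ with intensity $dt\,dz\,\mathsf m(dr)$, where
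\begin{equation}\label{eq:m}
\mathsf m(dr)=\frac{15\,\kappa}{8\pi q^2}\,f(r)\,\frac{dr}{r^6},\qquad \kappa>0 .
\end{equation}
The path hits the trap $(t,z,r)$ if $B_t$ lies in the ball $\ball(z,r)$. The number $N_{s,t}(B)$ of hits during $(s,t]$ is Poisson with mean $\lambda(t-s)$, where $\lambda=\int|\ball(0,r)|\,\mathsf m(dr)<\infty$. The normalized weight and partition functions are
\[
\mathcal W_{s,t}(B)=(1-q)^{N_{s,t}(B)}e^{q\lambda(t-s)},\qquad W_T=E_0[\mathcal W_{0,T}(B)],
\]
\[
Z_{s,t}(dx,dy)=E\big[\mathcal W_{s,t}(B)\,\1_{B_t\in dy}\,\big|\,B_s=x\big]\,dx .
\]
We write $Z_{s,t}(\varphi,\psi)=\iint\varphi(x)Z_{s,t}(dx,dy)\psi(y)$, and we also view $Z_{s,t}$ as an operator acting on either side. For $\beta=\infty$ the traps are hard and $W_T$ is a normalized survival probability. This is the Poisson polymer of Comets and Yoshida \cite{CY}, with heavy-tailed radii as in \cite{Lac12}. The environment is white in time and has spatial covariance
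\begin{equation}\label{eq:K}
K(x)=q^2\int|\ball(0,r)\cap\ball(x,r)|\,\mathsf m(dr)\le\frac{\kappa}{|x|^2},
\end{equation}
with equality for large $|x|$.

\begin{remark}
The decay $|x|^{-2}$ is the critical one identified by Lacoin \cite{Lac11}. Here criticality means that $dt\,dz\,r^{-6}dr$ is invariant under diffusive scaling. Thus $Z^\eps_{s,t}(\varphi,\psi):=\eps^3Z_{s/\eps^2,t/\eps^2}(\varphi(\eps\,\cdot),\psi(\eps\,\cdot))$ is the same model with $f(r)$ replaced by $f(r/\eps)$.
\end{remark}

In dimension two, Cosco, Cottini and Donadini \cite{CCD} found the intermediate disorder regime for Gaussian environments with critical correlation. They asked whether its critical point produces a colored analogue of the critical Stochastic Heat Flow of \cite{CSZ}, and they left $d\ge3$ open. Berger and Cottini \cite{BC} then found the exponential order of the planar free energy. Cao, Rang and Wu \cite{CRW2} proved that the planar critical limit is the usual Stochastic Heat Flow, so that the color is lost in the plane. We show that it survives in dimension three.

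For $d\ge3$, Mueller and Tribe \cite{MT} solved the stochastic heat equation with Gaussian noise of covariance $\kappa|x|^{-2}$ below the Hardy constant, and the free energy of the Gaussian polymer is known to vanish for small $\kappa$ \cite{CRW1}. For i.i.d.\ environments, Junk and Lacoin \cite{JL} recently placed the absolute value of the free energy at distance $u$ from criticality between $\exp(-u^{-1+o(1)})$ (for Gaussian weights) and $\exp(-u^{-1/3+o(1)})$. They raise the problem of finding the free energy up to constants, locating an intermediate disorder window, and proving convergence in that window. To our knowledge, this has not been done before for a random walk or Brownian polymer on $\mathbb Z^d$ or $\R^d$, $d\geq3$, with a nontrivial transition.

Our results require strong traps, namely $\beta\ge7$. They do not cover Gaussian environments, for a reason explained in Section~\ref{sec:open}.

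\subsection{Main results}
Let $\ee(\kappa)$ be the top of the spectrum of $\Delta+K$ on $L^2(\R^3)$, which is the growth rate of $\IE[W_T^2]$. By Hardy's inequality it vanishes for $\kappa\le1/4$. Lemma~\ref{lem:ground} provides a constant $c_f>0$ such that
\begin{equation}\label{eq:e}
\ee(\kappa)\sim c_f\exp\big(-2\pi/\sqrt{\kappa-1/4}\,\big),\qquad\kappa\downarrow1/4 .
\end{equation}
For $\vartheta\in\R$, the \emph{critical window} is defined by $\eps^{-2}\ee(\kappa_\eps)\to e^\vartheta$, that is,
\begin{equation}\label{eq:window}
\kappa_\eps=\frac14+\frac{\pi^2}{|\log\eps|^2}\Big(1+\frac{\vartheta-\log c_f+o(1)}{|\log\eps|}\Big).
\end{equation}
Let $G^\vartheta(x)=|x|^{-1/2}\mathrm K_0(e^{\vartheta/2}|x|)$, where $\mathrm K_0$ is the modified Bessel function. Let $H^\vartheta$ be the self-adjoint extension of $\Delta+\frac1{4|x|^2}$, defined on $C_c^\infty(\R^3\setminus\{0\})$, for which $H^\vartheta G^\vartheta=e^\vartheta G^\vartheta$. In the coordinates $(\frac{x_1+x_2}2,x_1-x_2)$ on $\R^6$, set $Q^\vartheta_t=e^{t\Delta/4}\otimes e^{tH^\vartheta}$. Finally, let $\eta_*$ be the scale-invariant process of traps given by $\kappa=1/4$ and $f\equiv1$.

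\begin{theorem}\label{thm:flow}
Let $\beta\in[7,\infty]$ and let $\kappa_\eps$ satisfy \eqref{eq:window}. As $\eps\to0$, the random measures $(Z^\eps_{s,t})_{s<t}$ converge in finite-dimensional distributions, for the vague topology on $\R^6$, to a family $(\SZ^\vartheta_{s,t})_{s<t}$. Its law depends on $\beta$ and $\vartheta$ but not on $f$. For $\varphi,\psi\in C_c(\R^3)$ the following properties hold.
\begin{enumerate}[label=(\roman*)]
\item \emph{Flow.} The family is invariant under space-time shifts and independent over disjoint time intervals. For $s<t<t'$, with $p_h$ the heat kernel,
\[
\int\varphi(x)\SZ^\vartheta_{s,t}(dx,dy)\,p_h(y-y')\,\SZ^\vartheta_{t,t'}(dy',dz)\psi(z)\xrightarrow[h\to0]{L^2}\SZ^\vartheta_{s,t'}(\varphi,\psi).
\]
\item \emph{Moments.} The variable $\SZ^\vartheta_{0,t}(\varphi,\psi)$ has mean $\langle\varphi,P_t\psi\rangle$, second moment $\langle\varphi^{\otimes2},Q^\vartheta_t\psi^{\otimes2}\rangle$, and a finite third moment.
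\item \emph{Scaling.} For $a>0$, $\SZ^\vartheta_{as,at}(\varphi(\cdot/\sqrt a),\psi(\cdot/\sqrt a))$ has the law of $a^{3/2}\SZ^{\vartheta+\log a}_{s,t}(\varphi,\psi)$.
\item \emph{Noise.} The convergence holds jointly with that of the rescaled traps to $\eta_*$, and $\IE[\SZ^\vartheta\,|\,\eta_*]=\SZ^{-\infty}$. Here $\SZ^{-\infty}$ is the $L^2$ limit, as $\ell\to0$, of the partition function in the traps of $\eta_*$ with radius larger than $\ell$. The flow $\SZ^\vartheta$ is not measurable with respect to $\eta_*$.
\end{enumerate}
\end{theorem}

\begin{remark}
The flow $\SZ^{-\infty}$ is the Poisson counterpart of the Mueller--Tribe solution, at the Hardy constant. The parameter $\vartheta$ adds a point interaction. Indeed, on radial functions, multiplication by $|x|^{1/2}$ conjugates $H^\vartheta$ to the planar Laplacian with a point interaction, which governs the second moment of the flow of \cite{CSZ}.
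\end{remark}

Our second result concerns the free energy $\mathfrak f(\kappa)=\lim_{T\to\infty}T^{-1}\IE\log W_T$. For $\beta<\infty$ the limit exists by superadditivity. It is nonpositive and nonincreasing in $\kappa$ by Jensen's inequality.

\begin{theorem}\label{thm:free}
Let $\beta\in[7,\infty)$. Then $\mathfrak f(\kappa)<0$ if and only if $\kappa>1/4$. There are $c,C>0$ such that, for $\kappa>1/4$ close to $1/4$,
\[
c\exp\Big(-\frac{2\pi}{\sqrt{\kappa-1/4}}\Big)\le-\mathfrak f(\kappa)\le C\exp\Big(-\frac{2\pi}{\sqrt{\kappa-1/4}}\Big).
\]
\end{theorem}

This is an essential singularity of Berezinskii--Kosterlitz--Thouless type. Its appearance for two quantum particles with an inverse-square potential is classical, see \cite{KLSS}. Theorem~\ref{thm:free} shows that it also governs the quenched polymer. In contrast, for i.i.d.\ environments in $d\ge3$ the free energy and the second moment have different critical points (see \cite{JL} for references).

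\subsection{Third moment estimates}
Both theorems rest on the fact that three replicas remain stable when two replicas are critical. For $x=(x_1,x_2,x_3)\in\R^9$, set $r_{ij}=|x_i-x_j|$, $\rho^2=\sum_{i<j}r_{ij}^2$ and
\[
K_3^*(x)=\frac{15}{32\pi}\int_0^\infty|\ball(x_1,r)\cap\ball(x_2,r)\cap\ball(x_3,r)|\,\frac{dr}{r^6}.
\]
In the traps $\eta_*$, three replicas feel the potential $\sum_{i<j}(4r_{ij}^2)^{-1}-qK^*_3$.

\begin{theorem}\label{thm:hardy}
If $1-e^{-7}\le q\le1$, there is $c>0$ such that for all $u\in C_c^\infty(\R^9)$,
\[
\frac12\int|\nabla u|^2\ge\int\Big(\sum_{i<j}\frac1{4r_{ij}^2}-qK_3^*+\frac c{\rho^2}\Big)u^2 .
\]
\end{theorem}

The inequality is false without the term $qK_3^*$, in agreement with the three-body collapse described in \cite{GWE}. Our proof starts from the product ansatz and the circumradius identity of \cite{HHLT}. This reduces the claim to showing that an eigenvalue on the space of triangles is less than $3/8$. The margin is about two percent, so we carry out that computation in full.

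\subsection{Strategy of the proofs}
For Theorem~\ref{thm:flow} we exchange two models one time slab at a time. This Lindeberg method was introduced for the planar flow by Tsai \cite{Tsai}, who works with four moments. Here we control only three, and the limit feels macroscopic traps. We therefore keep the large traps and exchange only the small ones.

The upper bound on $\mathfrak f$ uses coarse graining of a fractional moment \cite{Lac10}, with a size-biased test statistic in the spirit of \cite{BCT,BC}. Our statistic is a projection of the partition function conditionally on the large traps. For the lower bound, the planar case was treated by percolation in \cite{BN}. We instead add a random drift to the path, which restores a bounded second moment at a controlled cost.

\subsection*{Structure of the paper}
Sections~\ref{sec:two} and~\ref{sec:three} treat the second and third moments. Section~\ref{sec:incr} estimates the contribution of one slab. Theorems~\ref{thm:flow} and~\ref{thm:free} are proved in Sections~\ref{sec:flow} and~\ref{sec:free}. The eigenvalue bound behind Theorem~\ref{thm:hardy} is proved in Section~\ref{sec:shape}, which uses none of the earlier results. Section~\ref{sec:open} lists open questions, and Appendix~\ref{app} proves two technical lemmas.

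Throughout, $\beta\ge7$ and $\kappa\le1$. Constants $c,C$ may depend on $f$, $\beta$, the test functions and the time horizon, and on $\vartheta$ in Section~\ref{sec:flow}. We write $\langle x\rangle=(1+|x|^2)^{1/2}$.

\section{Second moment computations}\label{sec:two}
The exponential formula for Poisson processes gives
\[
\IE\prod_{i=1}^n\mathcal W_{s,t}(B^i)=\exp\int_s^tU_n(B^1_u,\dots,B_u^n)\,du,\qquad U_n=\iint\big[(1-q)^N-1+qN\big]\,dz\,\mathsf m(dr),
\]
where $N$ is the number of points $x_i$ in $\ball(z,r)$. The integrand is nonnegative. In particular $U_2=K(x_1-x_2)$ and
\begin{equation}\label{eq:U3}
U_3=\sum_{i<j}K(x_i-x_j)-K_3,\qquad K_3=q^3\int\Big|\bigcap_{i\le3}\ball(x_i,r)\Big|\,\mathsf m(dr).
\end{equation}
A superscript $\eps$ refers to the rescaled model, and $\ee_\eps=\eps^{-2}\ee(\kappa)$ is the top of the spectrum of $\Delta+K^\eps$. The two-particle semigroup is $Q^\eps_t=e^{t\Delta/4}\otimes e^{t(\Delta+K^\eps)}$.

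Given $\ell>0$, a trap of the rescaled model is \emph{large} if $r>\ell$ and \emph{small} otherwise. The superscripts $>$ and $<$ mean that only large or only small traps are kept. Note that $U_3^>\le C\ell^{-2}$, that $K^<$ is supported in $\{|x|\le2\ell\}$, and that averaging a partition function over a family of traps deletes that family.

\begin{lemma}[Ground state]\label{lem:ground}
The asymptotics \eqref{eq:e} holds. Under \eqref{eq:window}, the ground state of $\Delta+K^\eps$, suitably normalized, converges to $G^\vartheta$ in $L^2(\R^3)$.
\end{lemma}

\begin{lemma}[Localization]\label{lem:loc}
Let $V\ge0$ be bounded and supported in $\{|x|\le2\}$, with $\Delta+V\le R$ on $L^2(\R^3)$ for some $R\ge0$. Then $\|\langle x\rangle(e^{\Delta+V}-e^\Delta)\langle x\rangle\|\le Ce^R$, where $C$ is universal.
\end{lemma}

Both lemmas are proved in Appendix~\ref{app}.

\begin{lemma}[Convergence of the second moment]\label{lem:two}
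Under \eqref{eq:window}, $Q^\eps_t\to Q_t^\vartheta$ strongly on $L^2(\R^6)$. Moreover, for $t>0$ and nonnegative $g,h\in L^2(\R^6)$, the kernels satisfy
\[
\iint g(x)\,|Q^\eps_t-Q^\vartheta_t|(x,y)\,h(y)\,dx\,dy\longrightarrow0 .
\]
\end{lemma}
\begin{proof}
On $C_c^\infty(\R^3\setminus\{0\})$ the operator $\Delta+\frac1{4|x|^2}$ is nonpositive and has deficiency indices $(1,1)$, since only the radial sector is in the limit circle case \cite[Theorem X.10]{RS}. The function $G^\vartheta$ is an eigenfunction of the adjoint with a positive eigenvalue, so it is not in the domain of the closure. Hence $C_c^\infty(\R^3\setminus\{0\})+\mathbb CG^\vartheta$ is a core for a self-adjoint extension, which is $H^\vartheta$.

By \eqref{eq:K} and Lemma~\ref{lem:ground}, every $g$ in this core is the $L^2$ limit of functions $g_\eps$ with $(\Delta+K^\eps)g_\eps\to H^\vartheta g$. This implies strong resolvent convergence \cite[Theorem VIII.26]{RS}. The operators are uniformly bounded above, so the semigroups converge strongly.

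The kernels are nonnegative and bounded in $L^1_{\rm loc}$. They solve
\[
2\partial_tQ=\big(\tfrac12\Delta_x+\tfrac12\Delta_y+K^\eps(x_1-x_2)+K^\eps(y_1-y_2)\big)Q .
\]
The potential is locally bounded, uniformly in $\eps$, on $\{x_1\ne x_2,\ y_1\ne y_2\}$. By interior parabolic estimates the kernels are locally equicontinuous there, so they converge pointwise to the kernel of $Q_t^\vartheta$. Scheff\'e's lemma concludes the proof.
\end{proof}

\section{Third moment computations}\label{sec:three}

\subsection{A homogeneous supersolution}
Let $\mathsf R$ be the circumradius of the triangle $(x_1,x_2,x_3)$. Set $J=(r_{12}r_{13}r_{23})^{-1/2}$ and $\mathcal L=\frac12\Delta+\nabla\log J\cdot\nabla$. For a triangle with sides $a,b,c$ and opposite angles $A,B,C$, one has $\sum\cos A/(bc)=1/(2\mathsf R^2)$, where the sum runs over the three vertices. Therefore
\begin{equation}\label{eq:J}
\frac{\Delta J}{2J}=-\sum_{i<j}\frac1{4r_{ij}^2}+\frac1{8\mathsf R^2}.
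\end{equation}
Translation-invariant functions of degree $0$ are functions on the sphere $\mathbb S=\{\sum x_i=0,\ \rho=1\}$, of dimension five. Let $\Av$ be the average on $\mathbb S$ with density proportional to $J^2$. On such functions, $\mathcal A=\rho^2\mathcal L$ is symmetric for $\Av$, with Dirichlet form $\mathcal E(F)=\frac12\Av[\rho^2|\nabla F|^2]$. Since $\mathcal L\rho^2=9$ and $|\nabla\rho|^2=3$,
\begin{equation}\label{eq:radial}
\mathcal L(\rho^{-\zeta}F)=\rho^{-\zeta-2}\big(\mathcal AF-\tfrac32\zeta(1-\zeta)F\big).
\end{equation}
Define the bounded function $V_q=\rho^2\big((8\mathsf R^2)^{-1}-qK_3^*\big)$ on $\mathbb S$. The next proposition is proved in Section~\ref{sec:shape}.

\begin{proposition}\label{prop:shape}
For $1-e^{-7}\le q\le1$, the top $\Lambda$ of the spectrum of $\mathcal A+V_q$ satisfies $\Lambda<3/8$.
\end{proposition}

Let $\mathsf r=\min_{i<j}r_{ij}/\rho$. The differential inequalities below hold outside the collision set $\{\min r_{ij}=0\}$. This set has codimension three and is therefore polar.

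\begin{lemma}\label{lem:Theta}
There are $\zeta,\alpha\in(0,1/2)$ and a translation-invariant function $\Theta\asymp\rho^{-\zeta}$, homogeneous of degree $-\zeta$ and $C^2$ outside the collision set, such that
\[
|\nabla\log\Theta|\le C\rho^{-1}\mathsf r^{\alpha-1},\qquad\mathcal L\Theta+\rho^{-2}V_q\Theta\le-c\,\rho^{-2}\mathsf r^{\alpha-2}\,\Theta .
\]
\end{lemma}
\begin{proof}
The weight $J^2\asymp\mathsf r^{-1}$ on $\mathbb S$ is a Muckenhoupt $A_2$ weight. For such weights, the weighted Sobolev space embeds compactly in the weighted $L^2$ space. Moreover, nonnegative weak solutions of the weighted equation with a bounded potential are H\"older continuous and satisfy Harnack's inequality \cite{FKS,Gut}. Hence $\Lambda$ is a simple eigenvalue, with a positive eigenfunction $\chi$ that is $\alpha$-H\"older for some $\alpha<1/2$. Outside the collision set $V_q$ is locally Lipschitz, so $\chi$ is $C^2$ there. The interior gradient estimate on balls of radius $c\mathsf r$ gives $|\nabla\chi|\le C\mathsf r^{\alpha-1}$ on $\mathbb S$.

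Let $\Xi=\sum_{i<j}(r_{ij}/\rho)^\alpha$. Near a binary collision, $\mathcal L$ acts on functions of the small distance $r$ as $\partial_r^2+r^{-1}\partial_r+O(1)\partial_r$. Thus $\mathcal A\Xi\ge\alpha^2\mathsf r^{\alpha-2}-C\mathsf r^{-1}$. For $\epsilon_0\in(0,1)$, the function $\tilde\chi=\chi e^{-\epsilon_0\Xi}$ then satisfies
\[
\frac{\mathcal A\tilde\chi}{\tilde\chi}+V_q\le\Lambda-\epsilon_0\big(\alpha^2\mathsf r^{\alpha-2}-C\mathsf r^{2\alpha-2}\big)\le\Lambda+C\epsilon_0-\tfrac12\epsilon_0\alpha^2\mathsf r^{\alpha-2}.
\]
Choose $\epsilon_0$ small and $\zeta<1/2$ close to $1/2$, so that $\Lambda+C\epsilon_0<\frac32\zeta(1-\zeta)$. By \eqref{eq:radial}, $\Theta=\rho^{-\zeta}\tilde\chi$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hardy}]
By \eqref{eq:J} and Lemma~\ref{lem:Theta}, $J\Theta$ is a positive supersolution for the potential in the theorem. Writing $u=J\Theta\tilde u$ and integrating by parts proves the inequality for $u$ supported away from the collision set. Such functions are dense in $H^1(\R^9)$.
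\end{proof}

\subsection{The upper bound}
We now pass above the Hardy constant. Set $\theta=(1-2\zeta)/8$. Fix $\delta\in(0,\theta/12]$, small enough in terms of the constants of Lemma~\ref{lem:Theta}.

\begin{proposition}\label{prop:super}
Let $\eps>0$, $0<\omega\le1/4$ and $\frac14\le\kappa\le\frac14+\omega^2$. There is a positive function $g$ with $g(1)=1$ and $|rg'(r)|\le\delta g(r)$ such that $\Phi=e^{-\langle x\rangle}J\Theta\prod_{i<j}g(r_{ij})$ satisfies
\[
\tfrac12\Delta\Phi+\Big(U_3^\eps+\big(\tfrac14+\omega^2-\kappa\big)\sum_{i<j}r_{ij}^{-2}\Big)\Phi\le C\big(1+\eps^{-2}e^{-2\pi/\omega}\big)\Phi .
\]
\end{proposition}
\begin{proof}
The deficit $\mathsf d(x)=\kappa|x|^{-2}-K^\eps(x)$ is nonnegative. It is at least $\kappa/(2|x|^2)$ for $|x|\le c_1\eps$, where $c_1\in(0,1]$ depends only on $f$. A triple intersection of balls lies in each pairwise intersection, so $4\kappa qK^*_3-K_3^\eps\le\frac13\sum_{i<j}\mathsf d(x_i-x_j)$. By \eqref{eq:U3}, the potential in the statement is therefore at most
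\begin{equation}\label{eq:pot}
\sum_{i<j}r_{ij}^{-2}\big(\tfrac14+\omega^2-\tfrac1{12}\1_{r_{ij}\le c_1\eps}\big)-qK_3^* .
\end{equation}

We define $g$ through $\gamma(y)=rg'(r)/g(r)$, where $y=\log r$. Set $\gamma=\delta$ for $y\le y_1:=\log(c_1\eps)$. Then let $\gamma'=-\gamma^2-\omega^2$ until $\gamma$ reaches $-\delta$, which happens at
\[
y_2=y_1+\frac2\omega\arctan\frac\delta\omega\in\Big[y_1+\frac\pi\omega-\frac2\delta,\ y_1+\frac\pi\omega\Big].
\]
Set $\gamma=-\delta$ for $y\ge y_2$. The function $\phi=r^{-1/2}g$ on $\R^3$ is locally $C^{1,1}$ away from $0$, and $\Delta\phi/\phi=r^{-2}(\gamma'+\gamma^2-\frac14)$. Since $\delta^2+\omega^2\le\frac1{12}$,
\begin{equation}\label{eq:pair}
\frac{\Delta\phi}\phi+r^{-2}\big(\tfrac14+\omega^2-\tfrac1{12}\1_{r\le c_1\eps}\big)\le e^{-2y_2}\le C\eps^{-2}e^{-2\pi/\omega}.
\end{equation}

Let $\Phi_0=\Theta\prod\phi(r_{ij})$. We expand the Laplacian as in \eqref{eq:J}, using $|\gamma|\le\delta$ and the gradient bound on $\Theta$:
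\[
\frac{\Delta\Phi_0}{2\Phi_0}=\sum_{i<j}\frac{\Delta\phi}\phi(r_{ij})+\frac1{8\mathsf R^2}+\frac{\mathcal L\Theta}\Theta+O\big(\delta\rho^{-2}\mathsf r^{\alpha-2}\big).
\]
Add \eqref{eq:pot} to this identity. The pair terms are bounded by \eqref{eq:pair}. By Lemma~\ref{lem:Theta}, the sum of the other terms is negative for small $\delta$. Finally, $|x\cdot\nabla\log\Phi_0|\le C$, so the factor $e^{-\langle x\rangle}$ contributes a bounded term.
\end{proof}

Uniformly in the parameters, $\Phi$ is bounded below on compact sets, and
\begin{equation}\label{eq:Psi}
\Phi\le C\Psi,\qquad\text{where }\ \Psi(x)=e^{-|x|/2}\rho^{-\zeta}\prod_{i<j}r_{ij}^{-1/2-\delta}.
\end{equation}
Take $\kappa>1/4$ close to $1/4$ and $\omega^2=\kappa-1/4$. It\^o's formula, \eqref{eq:e} and Proposition~\ref{prop:super} give
\begin{equation}\label{eq:FK}
e^{t(\frac12\Delta+U_3^\eps)}\Phi\le e^{C(1+\ee_\eps)t}\,\Phi .
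\end{equation}
In particular, for bounded and compactly supported $\varphi\ge0$,
\begin{equation}\label{eq:third}
\IE\big[(\varphi Z^\eps_{0,t})^{\otimes3}\big]=\IE\big[(Z^\eps_{0,t}\varphi)^{\otimes3}\big]\le C_\varphi\,e^{C(1+\ee_\eps)t}\,\Psi .
\end{equation}

\section{Estimates on the increments}\label{sec:incr}
Let $I=(t,t']$ be a time slab of length at most $\tau\le1$, and set $\ell=\sqrt\tau$. We omit the superscript $\eps$. Let $u,v\ge0$ be random functions, independent of each other and of the traps in $I$. Define
\[
X^>=\langle u,(Z^>_I-P_{|I|})v\rangle,\qquad X^<=\langle u,(Z_I-Z_I^>)v\rangle .
\]

\begin{lemma}\label{lem:incr}
Assume that $\IE[(uZ_{t,s})^{\otimes3}]\le A\Psi$ for all $s\in I$, and that $\IE[v^{\otimes3}]\le A\Psi$. Then
\[
\IE|X^<|^3\le CA^2\tau^{1+\theta},\qquad\IE|X^>|^3\le CA^2\tau .
\]
\end{lemma}
\begin{proof}
Condition on $u$, $v$ and the large traps. Then $s\mapsto\langle uZ_{t,s},Z^>_{s,t'}v\rangle$ is a martingale with total increment $X^<$. It is the compensated Poisson integral of $-q\nu_{s-}(\ball(z,r))$ over the small traps, where $\nu_s$ is the measure with density $(uZ_{t,s})(Z^>_{s,t'}v)$. Set
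\[
Y_k=Y_k(s,r)=r^{-3}\int\nu_s(\ball(z,r))^k\,dz .
\]
Kunita's inequality \cite[Theorem 4.4.23]{App} bounds the third moment of a compensated Poisson integral by the $3/2$-th moment of its predictable bracket plus the expected sum of its cubed jumps. Together with Minkowski's inequality, it gives
\begin{equation}\label{eq:kunita}
\IE|X^<|^3\le C\Big(\int_Ids\int_0^\ell\|Y_2\|_{3/2}\frac{dr}{r^3}\Big)^{3/2}+C\int_Ids\int_0^\ell\IE[Y_3]\frac{dr}{r^3}.
\end{equation}

Let $h=t'-s$. By independence and $U_3^>\le C/\tau$, the density of $\IE[\nu_s^{\otimes3}]$ is at most $CA^2\,\Psi\cdot P_h^{\otimes3}\Psi$. Apply H\"older's inequality with exponent $5$ to the five factors of $\Psi$. It shows that $P_h^{\otimes3}\Psi$ is bounded by $C$ times the function obtained from $\Psi$ by replacing $\rho$ and each $r_{ij}$ with $\rho\vee\sqrt h$ and $r_{ij}\vee\sqrt h$.

Now $Y_3\le C\nu_s^{\otimes3}(\rho\le4r)$ and $Y_1Y_2\le C\nu_s^{\otimes3}(r_{12}\le2r)$. With $r_*=r\vee\sqrt h$, integration gives
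\begin{equation}\label{eq:Y}
\IE[Y_3]\le CA^2r^{9/2-\zeta-3\delta}\,r_*^{-3/2-\zeta-3\delta},\qquad\IE[Y_1Y_2]\le CA^2r^{5/2-\delta}\,r_*^{-1/2-\delta}.
\end{equation}
In the second bound, the integral over $x_3$ converges because $2+2\zeta+4\delta<3$.

By the Cauchy--Schwarz inequality $Y_2^2\le Y_1Y_3$, and hence $Y_2^{3/2}\le Y_3^{1/2}(Y_1Y_2)^{1/2}$. Therefore
\[
\|Y_2\|_{3/2}\le\big(\IE[Y_3]\,\IE[Y_1Y_2]\big)^{1/3}\le CA^{4/3}\,r^{(7-\zeta-4\delta)/3}\,r_*^{-(2+\zeta+4\delta)/3}.
\]
The integral of this bound against $r^{-3}dr$ over $(0,\infty)$ converges and equals $CA^{4/3}h^{(5-2\zeta-8\delta)/6-1}$. So the first term in \eqref{eq:kunita} is at most $CA^2\tau^{1+(1-2\zeta-8\delta)/4}$. By \eqref{eq:Y}, the second is at most $CA^2\tau\ell^{1-2\zeta-6\delta}$. Both are bounded by $CA^2\tau^{1+\theta}$.

For the second claim, repeat the argument with all traps treated as small. The bound on the bracket is unchanged. For $r\ge1$ we use $\IE[Y_3]\le CA^2$, so the jump term is at most $CA^2\tau$. Thus $\IE|X^>+X^<|^3\le CA^2\tau$. We conclude by Jensen's inequality, since $X^>$ is a conditional expectation of $X^>+X^<$.
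\end{proof}

By time reversal, the lemma also holds when the assumptions are made on $u$ and $Z_{s,t'}v$.

\section{Proof of Theorem~\ref{thm:flow}}\label{sec:flow}

\subsection{Convergence}
We construct all rescaled models from one Poisson process of points $(t,z,r,\mathsf a)$, $\mathsf a>0$, with intensity $\frac{15}{8\pi q^2}r^{-6}\,dt\,dz\,dr\,d\mathsf a$. The model with parameters $(\eps,\kappa,f)$ keeps the points with $\mathsf a\le\kappa f(r/\eps)$, and $\eta_*$ keeps those with $\mathsf a\le1/4$. Under \eqref{eq:window} the traps converge to $\eta_*$ in probability.

Fix finitely many intervals $(s_k,t_k]$ and nonnegative $\varphi_k,\psi_k\in C_c(\R^3)$. Let $\mathbf Z=(Z_{s_k,t_k}(\varphi_k,\psi_k))_k$. Let $F$ be bounded with three bounded derivatives, and let $\Gamma=e^{-\eta_*(\phi)}$ with $\phi\ge0$ continuous and compactly supported in $\R\times\R^3\times(0,\infty)$. Consider two models $(\eps_i,\kappa_i,f_i)$, $i=1,2$, that satisfy \eqref{eq:window} with the same $\vartheta$. We claim that
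\begin{equation}\label{eq:cauchy}
\IE[\Gamma F(\mathbf Z^1)]-\IE[\Gamma F(\mathbf Z^2)]\longrightarrow0\qquad\text{as }\eps_1,\eps_2\to0 .
\end{equation}
The measures $Z^\eps_{s,t}$ have a fixed locally finite mean, so they are tight. Hence \eqref{eq:cauchy} implies their convergence jointly with the traps, and shows that the limit does not depend on $f$.

Cut the time horizon into at most $C/\tau$ slabs of length at most $\tau$, with all $s_k,t_k$ among the endpoints. Take $\ell=\sqrt\tau$ smaller than all radii in the support of $\phi$. We write the difference in \eqref{eq:cauchy} as a telescopic sum over the slabs. The term of a slab $I$ uses model $1$ before $I$ and model $2$ after $I$, and compares the two models inside $I$.

With model $i$ inside $I$, the vector of partition functions is $\mathbf A+\mathbf X^>_i+\mathbf X^<_i$, where $\mathbf A$ does not depend on the traps in $I$. If $I\not\subset(s_k,t_k]$, the $k$-th coordinates of the two increments vanish. Otherwise they are the increments of Section~\ref{sec:incr}, with
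\[
u_k=\varphi_kZ^1_{s_k,t},\qquad v_k=Z^2_{t',t_k}\psi_k .
\]
By \eqref{eq:third}, Lemma~\ref{lem:incr} applies with $A=C$, forward in time for $i=1$ and backward for $i=2$.

Factor $\Gamma=\Gamma_I\Gamma_{I^c}$ according to the times of the traps. Then $\Gamma_I$ depends only on large traps, and $\|1-\Gamma_I\|_3\le C\tau^{1/3}$. Expand $F$ to second order around $\mathbf A+\mathbf X_i^>$. The linear term has mean zero, because $\mathbf X_i^<$ is centered given the large traps and everything outside $I$. Thus
\begin{equation}\label{eq:taylor}
\IE[\Gamma F(\mathbf A+\mathbf X_i^>+\mathbf X_i^<)]=\IE[\Gamma F(\mathbf A+\mathbf X_i^>)]+\tfrac12\IE\big[\Gamma_{I^c}F''(\mathbf A)(\mathbf X_i^<,\mathbf X_i^<)\big]+\mathrm{err},
\end{equation}
where
\[
|\mathrm{err}|\le C\big(\|1-\Gamma_I\|_3+\|\mathbf X_i^>\|_3+\|\mathbf X_i^<\|_3\big)\|\mathbf X_i^<\|_3^2\le C\tau^{1+2\theta/3}.
\]

We now fix $\tau$ and let $\eps_1,\eps_2\to0$. The large traps of both models eventually contain those of $\eta_*$, and the excess potentials are at most $C(\kappa_i-\frac14)/\ell^2$. The second moment formula then gives $\mathbf X_1^>-\mathbf X_2^>\to0$ in $L^2$. So the first terms on the right of \eqref{eq:taylor} agree in the limit.

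For the second terms, the covariance of the coordinates $k,l$ of $\mathbf X_i^<$, given the traps outside $I$, is
\[
\big\langle u_k\otimes u_l,\ (Q^i_{|I|}-Q^{i,>}_{|I|})\,v_k\otimes v_l\big\rangle .
\]
The ratio of the kernels $Q^{1,>}_{|I|}$ and $Q^{2,>}_{|I|}$ tends to $1$ uniformly. The remaining difference between $i=1$ and $i=2$ has $L^1$ norm at most
\[
\big\langle\IE[u_k\otimes u_l],\ |Q^1_{|I|}-Q^2_{|I|}|\ \IE[v_k\otimes v_l]\big\rangle .
\]
By the first part of Lemma~\ref{lem:two}, the two expectations converge in $L^2(\R^6)$. By its second part, the whole expression tends to $0$.

Summing over the slabs, the limit superior of the absolute value in \eqref{eq:cauchy} is at most $C\tau^{2\theta/3}$. Letting $\tau\to0$ proves \eqref{eq:cauchy}.

\subsection{Properties of the limit}
By \eqref{eq:third} the third moments are bounded, so (ii) follows from Lemma~\ref{lem:two}. Replacing $\eps$ with $\eps/\sqrt a$ gives (iii).

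Shift invariance and independence pass to the limit. For the remaining part of (i), let $u=\varphi Z^\eps_{s,t}$ and $v=Z^\eps_{t,t'}\psi$. Then $\langle u,v\rangle=Z^\eps_{s,t'}(\varphi,\psi)$ and
\[
\IE\big[\langle u,(1-P_h)v\rangle^2\big]=\big\langle Q^\eps_{t-s}\varphi^{\otimes2},\,(1-P_h)^{\otimes2}Q^\eps_{t'-t}\psi^{\otimes2}\big\rangle .
\]
By Lemma~\ref{lem:two}, this tends to $0$ as $\eps\to0$ and then $h\to0$. For fixed $h$, $\langle u,P_hv\rangle$ converges jointly in law to the integral in (i), since the contribution of distant intermediate points has uniformly small mean. Fatou's lemma gives (i).

For (iv), let $Z^{*,\ell}$ be the partition function in the traps of $\eta_*$ with $r>\ell$. For small $\eps$, the conditional expectation of $Z^\eps$ given these traps is $Z^{*,\ell}$. By joint convergence and uniform integrability, the same is true of $\SZ^\vartheta$. Martingale convergence as $\ell\to0$ gives $\IE[\SZ^\vartheta|\eta_*]=\SZ^{-\infty}$, with convergence in $L^2$. By Hardy's inequality, the second moment operators of $Z^{*,\ell}$ are contractions on $L^2(\R^6)$, hence so are those of $\SZ^{-\infty}$. On the other hand $\|Q_t^\vartheta\|=\exp(te^\vartheta)>1$. Thus $\SZ^\vartheta\ne\SZ^{-\infty}$, and $\SZ^\vartheta$ is not a function of $\eta_*$.\qed

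\section{Proof of Theorem~\ref{thm:free}}\label{sec:free}
We show that $c\,\ee(\kappa)\le-\mathfrak f(\kappa)\le C\ee(\kappa)$ for $\kappa>1/4$ close to $1/4$. The theorem then follows from \eqref{eq:e} and the monotonicity of $\mathfrak f$.

\subsection{The upper bound}
Let $R$ be large, and set
\[
n=\lceil e^{R^2}\rceil,\qquad\tau=1/n,\qquad\ell=\sqrt\tau,\qquad L=\log(1/\ell).
\]
Given $\kappa$, choose $\eps$ such that $\ee_\eps=R/\tau$. The statements below hold for $\kappa$ close enough to $1/4$, depending on $R$. The constants do not depend on $R$.

Let $\varphi$ be the indicator of $[-\frac12,\frac12]^3$, and let $Z=Z^\eps_{0,1}(\varphi,\varphi)$. Write $Z^>=\IE[Z\,|\,\text{large traps}]$. For $I_j=((j-1)\tau,j\tau]$, define
\[
X_j=\IE[Z\,|\,\text{large traps, and all traps in }I_j]-Z^>,\qquad X=\sum_{j=1}^nX_j .
\]
Given the large traps, the $X_j$ are independent and centered. Therefore $\sigma^2:=\IE[X^2]=\IE[ZX]$.

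\begin{lemma}\label{lem:stat}
As $R\to\infty$, we have $\sigma^2\ge e^{R-o(R)}$ and $\IE[ZX^2]\le e^{2R+o(R)}$.
\end{lemma}
\begin{proof}
\emph{The variance.} We have
\[
\IE[X_j^2]=\big\langle Q^>_{(j-1)\tau}\varphi^{\otimes2},\,(Q^\eps_\tau-Q_\tau^>)\,Q^>_{1-j\tau}\varphi^{\otimes2}\big\rangle ,
\]
and the kernel in the middle is nonnegative. For $|x|\ge2\ell$ we have $K^>(x)\ge1/(4|x|^2)$. The Doob transform of $\Delta+1/(4|x|^2)$ by $|x|^{-1/2}$ turns $|x|$ into the modulus of a planar Brownian motion. Started at a distance in $[3\ell,4\ell]$, this process avoids $[0,2\ell]$ up to time $t\in[\frac14,\frac34]$ and ends in $[\frac14,\frac12]$ with probability at least $c/L$. Hence, for such $t$,
\[
Q_t^>\varphi^{\otimes2}\ge c\,\ell^{-1/2}L^{-1}\quad\text{if }\ x_1-x_2\in\mathsf A:=\{3\ell\le|x|\le4\ell\}\ \text{ and }\ |x_1+x_2|\le1 .
\]
Keeping only the ground state and applying Lemma~\ref{lem:ground} with $e^\vartheta=R/\ell^2$, we get
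\[
\big\langle\1_{\mathsf A},\,(e^{\tau(\Delta+K^\eps)}-e^{\tau(\Delta+K^>)})\1_{\mathsf A}\big\rangle\ge\ell^3\big(e^{R-C\sqrt R}-C\big).
\]
Summing over the slabs in $[\frac14,\frac34]$ gives $\sigma^2\ge cL^{-2}e^{R-C\sqrt R}$. This proves the first bound, since $L\le R^2$.

\emph{The third moment.} Apply Proposition~\ref{prop:super} to the large traps, with $(\eps,f,\omega)$ replaced by $(\ell,\1_{(1,\infty)},\pi/L)$. Call the resulting functions $\tilde g$ and $\tilde\Phi$. As in the proof of Theorem~\ref{thm:hardy}, the supersolution yields the form inequality
\[
\mathsf H:=C_0-\tfrac12\Delta-U_3^>\ge L^{-2}\sum_{i<k}r_{ik}^{-2}.
\]
Let $\mathsf G_{ik}=(1+r_{ik}^2/\tau)^{-1/2}$. Then $\mathsf G_{ik}^2\le1$ and $\mathsf G_{ik}^2\le L^2\tau\mathsf H$. Splitting $h\in L^2(\R^9)$ at the spectral level $1/\tau$ of $\mathsf H$ gives
\begin{equation}\label{eq:G}
\|\mathsf G_{ik}h\|^2\le4L^2\langle h,(1-e^{-\tau\mathsf H})h\rangle .
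\end{equation}
Define the following operators, which have symmetric nonnegative kernels:
\[
S=e^{\tau(\frac12\Delta+U_3^>)},\qquad\mathcal D_{ik}=e^{\tau(\frac12\Delta+U_3^>+K^<(x_i-x_k))}-S .
\]
In the Feynman--Kac formula for $\mathcal D_{ik}$, bound $\tau U_3^>$ by a constant. Then rescale space by $\ell$ and apply Lemma~\ref{lem:loc} to the variable $x_i-x_k$. This gives $\langle h,\mathcal D_{ik}h\rangle\le Ce^R\|\mathsf G_{ik}h\|^2$. By \eqref{eq:G}, with $p=c\,e^{-R}L^{-2}$, the operator $e^{-C_0\tau}(S+p\sum_{i<k}\mathcal D_{ik})$ is at most $1$ as a form. Its kernel is nonnegative, so it is a contraction. Thus
\begin{equation}\label{eq:dilute}
\Big\langle\varphi^{\otimes3},\Big(S+p\sum_{i<k}\mathcal D_{ik}\Big)^n\varphi^{\otimes3}\Big\rangle\le e^{C_0}.
\end{equation}
All terms in the expansion of \eqref{eq:dilute} in powers of $p$ are nonnegative. For $j<j'$, the moment formula gives
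\begin{align*}
\IE[ZX_jX_{j'}]&=\langle\varphi^{\otimes3},S^{j-1}\mathcal D_{12}S^{j'-j-1}\mathcal D_{13}S^{n-j'}\varphi^{\otimes3}\rangle,\\
\IE[Z^>X_j^2]&=\langle\varphi^{\otimes3},S^{j-1}\mathcal D_{23}S^{n-j}\varphi^{\otimes3}\rangle .
\end{align*}
Also $\IE[ZX_j^2]=\IE[Z^>X_j^2]+\IE[X_j^3]$. Consequently
\[
\IE[ZX^2]\le Cp^{-2}+\sum_j\IE|X_j|^3 .
\]

It remains to bound the last sum. For $I_j=(t,t']$, the variable $X_j$ is the increment $X^<$ of Section~\ref{sec:incr}, with $u=\varphi Z^>_{0,t}$ and $v=Z^>_{t',1}\varphi$. The third moments of $u$ and $v$ are at most $C\tilde\Phi$. Let $g,\Phi$ be the functions of the full model, as in \eqref{eq:FK}. The logarithmic derivative of $\tilde g$ takes the maximal value $\delta$ for $r\le c_1\ell$, and the minimal value $-\delta$ for $r\ge1$. Hence $\tilde g\le C\ell^{-2\delta}g$ everywhere, and $\tilde\Phi\le C\tau^{-3\delta}\Phi$. By \eqref{eq:Psi} and \eqref{eq:FK}, Lemma~\ref{lem:incr} applies with $A=Ce^{CR}\tau^{-3\delta}$. So the sum is at most $Ce^{CR}\tau^{\theta/2}$, which tends to $0$.
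\end{proof}

Let $\mathcal B=\{|X|>\sigma^2/2\}$. Since $\IE Z\le1$, the Cauchy--Schwarz inequality gives
\[
\sigma^2=\IE[ZX]\le\sigma^2/2+\IE[ZX^2]^{1/2}\,\IE[Z\1_{\mathcal B}]^{1/2}.
\]
By Lemma~\ref{lem:stat} and Chebyshev's inequality,
\begin{equation}\label{eq:event}
\IE[Z\1_{\mathcal B}]\ge e^{-o(R)},\qquad\IP(\mathcal B)\le e^{-R+o(R)}.
\end{equation}
Let $T=2\lceil e^{R/10}\rceil$. Let $\mathcal B_{j,z}$ be the shift of $\mathcal B$ by $2j+1$ in time and by $z\in\mathbb Z^3$ in space. Let $\mathcal B^*$ be the union of these events over $0\le j<T/2$ and $|z|\le T$. Then $\IP(\mathcal B^*)\le CT^4e^{-R+o(R)}\to0$.

Partition $\R^3$ into cubes $\square_y$, $y\in\mathbb Z^3$, of side $\sqrt T$. Let $\mu$ be any probability measure on $\square_0$. Consider the joint law of the path and the traps that has density $\mathcal W_{0,T}(B)$, with $B_0\sim\mu$. Under this law $B$ is still a Brownian motion. Let $z_j$ be the lattice point nearest to $B_{2j}$. Given the past at time $2j$, the density of $B_{2j+1}$ is bounded below on the unit cube centered at $z_j$. So $\mathcal B_{j,z_j}$ has conditional probability at least $c\,\IE[Z\1_{\mathcal B}]$. By \eqref{eq:event}, uniformly in $\mu$,
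\[
\IE\big[Z^\eps_{0,T}(\mu,1)\1_{(\mathcal B^*)^c}\big]\le(1-e^{-o(R)})^{T/2}+P_\mu\Big(\max_{t\le T}|B_t|>T-1\Big)\longrightarrow0 .
\]
Splitting according to $\mathcal B^*$ and using the Cauchy--Schwarz inequality, we get $\sup_\mu\IE[Z^\eps_{0,T}(\mu,1)^{1/2}]\to0$ as $R\to\infty$. By Jensen's inequality we also have $\IE[Z^\eps_{0,T}(\mu,\square_y)^{1/2}]\le Ce^{-c|y|^2}$. We can therefore fix $R$ such that, for all $\kappa$ close to $1/4$,
\[
\sup_\mu\sum_{y\in\mathbb Z^3}\IE\big[Z^\eps_{0,T}(\mu,\square_y)^{1/2}\big]\le e^{-1}.
\]
Decompose $Z^\eps_{0,kT}$ according to the cubes visited at the times $T,2T,\dots,kT$. Subadditivity of the square root and independence in time give $\IE[Z^\eps_{0,kT}(\delta_0,1)^{1/2}]\le e^{-k}$. By Jensen's inequality,
\[
\mathfrak f(\kappa)\le-\frac{2\eps^2}T=-\frac{2\tau}{RT}\,\ee(\kappa).
\]

\subsection{The lower bound}
Now choose $\eps$ such that $\ee_\eps=1$, and take $\ell=1$. Let $W_n$ and $W_n^<$ denote the point-to-plane partition functions of the rescaled model, with all traps and with the small traps only. Every path hits large traps at a bounded rate. Jensen's inequality under the polymer measure of the small traps therefore gives $\IE\log W_n\ge\IE\log W_n^<-Cn$. It suffices to show that
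\begin{equation}\label{eq:lowgoal}
\liminf_{n\to\infty}n^{-1}\IE\log W_n^<\ge-C,
\end{equation}
with $C$ independent of $\kappa$, since this yields $\mathfrak f(\kappa)\ge-C\eps^2=-C\ee(\kappa)$.

Let $M$ be a large integer. We define a new path measure with i.i.d.\ increments $(t\mathsf v+\mathsf b_t)_{t\le1}$ over unit time intervals. Here $\mathsf v$ is uniform on $\ball(0,M)$, and $\mathsf b$ is an independent Brownian motion conditioned to have diameter at most $1$. By the Cameron--Martin formula, the density of this measure with respect to Wiener measure is at most $e^{CM^2}$ per unit time. So its partition function $\tilde W_n$ in the small traps has mean one and satisfies $W_n^<\ge e^{-CM^2n}\tilde W_n$.

We have $\IE[\tilde W_n^2]=\mathcal T^n1(0)$, where
\[
\mathcal Th(x)=E\big[e^{\int_0^1K^<(x+Y_t)dt}\,h(x+Y_1)\big],\qquad Y_t=t\mathsf w+\mathsf b_t-\mathsf b_t',\qquad\mathsf w=\mathsf v-\mathsf v',
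\]
and primes denote independent copies. Let $\mathcal T_0$ be the same operator without the potential, and let $\mathcal D=\mathcal T-\mathcal T_0$. These kernels are nonnegative, and symmetric by time reversal. The Fourier multiplier of $\mathcal T_0$ lies between $0$ and $1-c\min(1,M^2|k|^2)$. Splitting $h$ at frequency $1/M$ and applying Hardy's inequality to the low frequencies gives
\begin{equation}\label{eq:trans}
\|h\1_{\ball(0,10M)}\|^2\le C\langle h,(1-\mathcal T_0)h\rangle .
\end{equation}

Fix $\mathsf w$. A path contributes to $\mathcal D$ only if it meets $\{|x|\le2\}$. In that case, for some $j\in\{0,\dots,M\}$, it starts in $\ball(-j\mathsf w/M,9)$ and ends in $\ball((M-j)\mathsf w/M,9)$. After removing the conditioning, the kernel is at most $C$ times that of $\exp(\Delta+\mathsf w\cdot\nabla+K^<)$. This operator has norm at most $e$, because $\Delta+K^<\le1$ and $\mathsf w\cdot\nabla$ is antisymmetric. The density of $\mathsf w$ is at most $CM^{-3}$, so
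\[
E\,\|h\1_{\ball(\pm j\mathsf w/M,9)}\|^2\le C(1+j)^{-3}\|h\1_{\ball(0,10M)}\|^2 .
\]
By the Cauchy--Schwarz inequality,
\[
\langle h,\mathcal Dh\rangle\le C\sum_{j=0}^M\frac{\|h\1_{\ball(0,10M)}\|^2}{(1+j)^{3/2}(1+M-j)^{3/2}}\le CM^{-3/2}\|h\1_{\ball(0,10M)}\|^2 .
\]
By \eqref{eq:trans}, we can fix $M$, independently of $\kappa$, such that $\mathcal D\le\frac12(1-\mathcal T_0)$.

It follows that $\|\mathcal T\|\le1$ and that $(1-s\mathcal T)^{-1}\le2(1-s\mathcal T_0)^{-1}$ for $s\in(0,1)$. Since $|k|^{-2}$ is locally integrable in $\R^3$, we get $\sum_k\langle\1_\ball,\mathcal T^k\1_\ball\rangle<\infty$ for every ball $\ball$. Now $\mathcal T^n1=1+\sum_{k<n}\mathcal T^k\mathcal D1$. For fixed $\kappa$, both $\mathcal D1$ and the density of $\mathcal T(0,\cdot)$ are bounded and compactly supported. Hence $\sup_n\IE[\tilde W_n^2]<\infty$. By the Paley--Zygmund inequality,
\[
\inf_n\IP\big(\log W_n^<\ge-CM^2n-\log2\big)>0 .
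\]

Finally, adding one trap changes $\log W_n^<$ by at most $\beta$ times the polymer probability of hitting it. The Poincar\'e inequality for Poisson processes \cite[Theorem 18.7]{LP} bounds the variance by the expected integral of the squared add-one cost. So $\Var(\log W_n^<)\le C_\kappa n$, and Chebyshev's inequality gives \eqref{eq:lowgoal}.\qed

\section{An eigenvalue problem on the space of triangles}\label{sec:shape}
We prove Proposition~\ref{prop:shape}. In this section $a,b,c$ are the sides of the triangle, $A,B,C$ are the opposite angles, and $\sum$ runs over the three vertices.

The principal eigenfunction is simple, hence invariant under isometries and permutations. It therefore suffices to bound $\Av[V_qF^2]-\mathcal E(F)$ for invariant polynomials $F$ on $\mathbb S$. These are smooth symmetric functions of $(a,b,c)$. Lebesgue measure on $\R^6$ projects to a multiple of $abc\,da\,db\,dc$, and $J^2=(abc)^{-1}$. So $\Av$ is the uniform average over the spherical triangle cut out of $\{a^2+b^2+c^2=1\}$ by the triangle inequalities. Its area is
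\[
\Omega=3\arccos\tfrac13-\pi=0.551285\ldots
\]
We write
\[
V_q=\Upsilon/8-q\,\mathsf k,\qquad\Upsilon=\rho^2/\mathsf R^2=4\sum\sin^2A\le9,\qquad\mathsf k=\rho^2K_3^* .
\]

\begin{lemma}[Spectral gap]\label{lem:gap}
For $F$ as above, $\mathcal E(F)\ge24\Var(F)$, where the variance refers to $\Av$.
\end{lemma}
\begin{proof}
Extend $F$ to a function of degree $0$. Write $a=y_2+y_3$, $b=y_1+y_3$, $c=y_1+y_2$, and work on the simplex $y_1+y_2+y_3=1$. Let $F_i=\partial F/\partial y_i$, so that $\sum y_iF_i=0$, and let $\mathcal I=\sum y_iF_i^2$. The vertex with angle $C$ contributes to $|\nabla F|^2$ the term
\[
F_a^2+F_b^2+2\cos C\,F_aF_b=\cos^2\tfrac C2\,F_3^2+\sin^2\tfrac C2\,(F_1-F_2)^2=\frac{y_3F_3^2+y_1y_2(F_1-F_2)^2}{ab}=\frac c{ab}\,\mathcal I .
\]
Thus $|\nabla F|^2=\rho^2\mathcal I/(abc)$.

The form $\int\mathcal I\,dy$ is that of the Wright--Fisher operator $\sum y_i(\delta_{ij}-y_j)\partial_{ij}+\sum(1-3y_i)\partial_i$. Its eigenfunctions are polynomials, with eigenvalue $-n(n+2)$ in degree $n$. Symmetric polynomials of degree one are constant on the simplex. So $\int\mathcal I\,dy\ge8\int(F-m)^2dy$, where $m$ is the flat mean of $F$.

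On the simplex, $\Av$ has density proportional to $\rho^{-3}$. Since $\rho^2\ge4/3$ and $abc\le8/27$,
\[
\int\frac{\rho}{2abc}\,\mathcal I\,dy\ge\frac{27}{16}\Big(\frac43\Big)^{1/2}\cdot8\cdot\Big(\frac43\Big)^{3/2}\int(F-m)^2\rho^{-3}dy=24\int(F-m)^2\rho^{-3}dy .\qedhere
\]
\end{proof}

Let $h(t)=2\int_t^1\sqrt{1-s^2}\,ds$, so that $h(\cos A)=A-\sin A\cos A$.

\begin{lemma}[The three-body term]\label{lem:K3}
We have $K_3^*=\frac1{4\pi}\sum h(\cos A)/a^2$ and $3/8\le\mathsf k\le1/2$.
\end{lemma}
\begin{proof}
Integrating first over $r$ and then in the direction normal to the triangle gives
\[
K_3^*=\frac3{32\pi}\int_{\R^3}\max_i|z-x_i|^{-5}dz=\frac1{8\pi}\int_{\R^2}\max_i|z-x_i|^{-4}dz .
\]
The three planar regions in which a given vertex is the farthest are separated by three rays. These start at the circumcenter and follow the perpendicular bisectors. Integrate over each region in polar coordinates around its vertex. The ray on the bisector of the side $a$ contributes $2\cdot\frac12\int_{\pi/2-A}^{\pi/2}4a^{-2}\cos^2\phi\,d\phi=2h(\cos A)/a^2$. This proves the formula.

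Let $\Pi=\sin A\sin B\sin C$. We have $\rho^2=2a^2+2bc\cos A$, $\sum h(\cos A)=\pi-2\Pi$ and $\Pi=bc\sin^3A/a^2$. Therefore
\[
\mathsf k=\frac12-\frac1{2\pi}\sum\frac{bc}{a^2}\,j(\cos A),\qquad j(t)=\tfrac23(1-t^2)^{3/2}-th(t)=\int_t^1h\ge0 .
\]
The function $\frac\pi4(1-t)^2-j(t)$ is even and vanishes at $1$. Its derivative is convex on $[0,1]$ and vanishes at both ends. So the function is nonnegative, which means that $j(\cos A)\le\pi\sin^4\frac A2$. Since $a^2\ge4bc\sin^2\frac A2$ and $\sum\sin^2\frac A2\le1$, we get $\mathsf k\ge3/8$.
\end{proof}

\begin{lemma}[Averages]\label{lem:av}
We have $\Av[\Upsilon]=6\sqrt2/\Omega-9=6.3918\ldots$, $\Var(\Upsilon)\le5.965$ and $\Av[\mathsf k]\ge0.4307$.
\end{lemma}
\begin{proof}
Use the coordinates $t=\cos A$ and $s=\sin\phi=2bc/(b^2+c^2)$. Then $a^2=(b^2+c^2)(1-st)$ and $\rho^2=(b^2+c^2)(2-st)$. Let $F$ have degree $-2$ and be symmetric in $b,c$. Then
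\begin{equation}\label{eq:coord}
\Omega\Av[\rho^2F]=\int_{\rho\le1}F\,da\,db\,dc=\int_0^{\pi/2}d\phi\int_{-1}^1\frac{s\,(b^2+c^2)F}{2\sqrt{(1-st)(2-st)}}\,dt .
\end{equation}

\emph{The mean of $\Upsilon$.} Apply \eqref{eq:coord} to $F=\cos A/(bc)$, substitute $\xi=st$ and integrate over $\phi$. Since $\mathsf R^{-2}=2\sum\cos A/(bc)$,
\[
\Omega\Av[\Upsilon]=6\int_{-1}^1\operatorname{sgn}(\xi)\sqrt{\frac{1+\xi}{2-\xi}}\,d\xi=6\sqrt2-9\Omega .
\]

\emph{The variance of $\Upsilon$.} In the coordinates $(\mathsf R,A,B)$ we have $da\,db\,dc=8\mathsf R^2\Pi\,d\mathsf R\,dA\,dB$. So $\Av$ has density $8\Omega^{-1}\Upsilon^{-3/2}\Pi$ in the angles. Elementary integration gives $\iint\Pi=3\pi/8$ and $\iint\Pi\cos2A=-3\pi/32$. As $\Upsilon=6-2\sum\cos2A$, we obtain
\[
\Av[\Upsilon^{3/2}]=\frac{3\pi}\Omega,\qquad\Av[\Upsilon^{5/2}]=\frac{45\pi}{2\Omega}.
\]
By the Cauchy--Schwarz inequality, $\Av[\Upsilon^2]\le\sqrt{135/2}\,\pi/\Omega<46.8194$. Since $\Av[\Upsilon]^2>40.855$, the bound on the variance follows.

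\emph{The mean of $\mathsf k$.} Let $\mathcal H(\xi)=\sqrt{(2-\xi)/(1-\xi)}$, so that $2\mathcal H'=(1-\xi)^{-3/2}(2-\xi)^{-1/2}$. Apply \eqref{eq:coord} to $F=h(\cos A)/a^2$ and integrate by parts in $t$:
\[
\Omega\Av[\mathsf k]=\frac34\int_0^{\pi/2}\Big(\frac2\pi\int_{-1}^1\mathcal H(st)\sqrt{1-t^2}\,dt-\mathcal H(-s)\Big)d\phi .
\]
The substitution $u^2=(1-s)/(2+s)$ gives $\int_0^{\pi/2}\mathcal H(-s)\,d\phi=\arccos\frac13+\frac{\log3}{\sqrt2}$. Write $\mathcal H=\sqrt2\sum k_m\xi^m$ and $c_n=4^{-n}\binom{2n}n$. Then
\begin{equation}\label{eq:series}
\Omega\Av[\mathsf k]=\frac34\Big(\frac\pi{\sqrt2}\sum_{n\ge0}\frac{k_{2n}c_n^2}{n+1}-\arccos\frac13-\frac{\log3}{\sqrt2}\Big).
\end{equation}
The equation $(1-\xi)(2-\xi)\mathcal H'=\mathcal H/2$ gives $k_0=1$, $k_1=1/4$ and
\[
2(m+1)k_{m+1}=(3m+\tfrac12)k_m-(m-1)k_{m-1}.
\]
This yields the following values, rounded down.
\[
\begin{array}{c|ccccc}
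n&1&2&3&4&5\\\hline
k_{2n}&0.218750&0.177246&0.151412&0.133871&0.121129\\
k_{2n}c_n^2/(n+1)&0.027343&0.008308&0.003696&0.002001&0.001222
\end{array}
\]

For the tail, note that $(2-\xi)^{-1/2}$ generates a probability law $(d_i)$ with mean $1/2$, and that $(1-\xi)^{-3/2}=\sum(2m+1)c_m\xi^m$. Since $c_m$ decreases, the $m$-th coefficient of $2\mathcal H'$ is at least $\sum_{i\ge0}d_i(2m-2i+1)c_m=2mc_m$. Hence $\sqrt2\,k_m\ge\frac{2m-2}{2m-1}c_m$. Moreover, $(n+\frac13)c_n^2$ decreases to $1/\pi$. For $n\ge6$ it follows that
\[
\frac{k_{2n}c_n^2}{n+1}\ge\frac1{2\pi^{3/2}}\,\frac{n-\frac12}{(n-\frac14)(n+\frac16)^{1/2}(n+\frac13)(n+1)}\ge\frac{(n+\frac34)^{-5/2}}{2\pi^{3/2}}.
\]
In the last step we used $(n+\frac13)(n+1)\le(n+\frac34)^2$ and $(n-\frac14)^2(n+\frac16)\le(n-\frac12)^2(n+\frac34)$. By convexity,
\[
\sum_{n\ge6}(n+\tfrac34)^{-5/2}\ge\tfrac23(6.75)^{-3/2}+\tfrac12(6.75)^{-5/2}>0.04223 .
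\]
So the tail is at least $0.00379$, and the series in \eqref{eq:series} is at least $1.04636$. This gives $\Av[\mathsf k]\ge0.4307$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shape}]
By Lemmas~\ref{lem:K3} and~\ref{lem:av},
\[
\Av[V_1]\le0.3683,\qquad V_1\le\tfrac34,\qquad\Var(V_1)\le\Big(\frac{\sqrt{5.965}}8+\frac1{16}\Big)^2\le0.136 .
\]
Write $F=m+F_0$ with $\Av[F_0]=0$, and let $\|\cdot\|$ be the $L^2(\Av)$ norm. By Lemma~\ref{lem:gap},
\begin{align*}
\Av[V_1F^2]-\mathcal E(F)&\le0.3683\,m^2+2\sqrt{0.136}\,|m|\,\|F_0\|-23.25\,\|F_0\|^2\\
&\le\Big(0.3683+\frac{0.136}{23.25}\Big)m^2\le0.3742\,\|F\|^2 .
\end{align*}
Finally, $V_q\le V_1+e^{-7}/2\le V_1+0.0005$. Hence $\Lambda\le0.3747<3/8$.
\end{proof}

\section{Concluding remarks and open questions}\label{sec:open}
\begin{itemize}
\item A restriction on $\beta$ is inherent to the third moment method. If $q\le4/5$, Lemmas~\ref{lem:K3} and~\ref{lem:av} give $\Av[V_q]>3/8$, so Theorem~\ref{thm:hardy} fails. This includes the three-particle potential of Gaussian noise, which corresponds to $q=0$. Extending our theorems to that case would require a bound on a moment of order strictly between $2$ and $3$.
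\item Does $\mathfrak f(\kappa)/\ee(\kappa)$ converge as $\kappa\downarrow1/4$? The natural candidate for the limit is the quenched Lyapunov exponent of $\SZ^0$.
\item Theorem~\ref{thm:flow}(iv) shows that $\SZ^\vartheta$ contains more randomness than $\eta_*$. It would be interesting to describe the noise that it generates, and to characterize the flow without using an approximation.
\item For $\kappa$ slightly below $1/4$, the operator $\Delta+\kappa|x|^{-2}$ has a second scale-invariant self-adjoint extension. We expect that a suitable excess of small traps produces a second scale-invariant flow, and a transition at which the free energy vanishes as a power.
\end{itemize}

\appendix
\section{Proof of Lemmas~\ref{lem:ground} and~\ref{lem:loc}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:ground}]
Let $\omega=\sqrt{\kappa-1/4}$, and choose $r_0$ such that $K=\kappa/|x|^2$ for $|x|\ge r_0$. A radial function $r^{-1/2}w(\log r)$ solves the eigenvalue equation with eigenvalue $\ee$ if and only if
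\[
w''=\big(\tfrac14-r^2K+\ee r^2\big)w .
\]
Let $w$ be the solution that is regular at the origin, normalized by $w(y)\sim e^{y/2}$ as $y\to-\infty$. At $(\kappa,\ee)=(\frac14,0)$ the coefficient is nonnegative, so $w$ and $w'$ are positive. Let $m_0>0$ be the value of $w'/w$ at $\log r_0$. For $(\kappa,\ee)$ near $(\frac14,0)$, continuity shows that $w,w'>0$ on $(-\infty,\log r_0]$, and that $w'/w=m_0+o(1)$ at $\log r_0$.

For $r\ge r_0$, the decaying solution is $\mathrm K_{i\omega}(z)$ with $z=\sqrt\ee\,r$. For $z\le1$, its power series gives
\[
\mathrm K_{i\omega}(z)=-\sqrt{\frac\pi{\omega\sinh\pi\omega}}\Big(\sin\phi(z)+O\big(\omega z^2\log\tfrac2z\big)\Big),\qquad\phi(z)=\omega\log\frac z2-\arg\Gamma(1+i\omega).
\]
The same error bound holds after applying $z\partial_z$. When $\phi+\pi$ is of order $\omega$, the matching condition at $r_0$ therefore reads $\omega\cot\phi=m_0+o(1)$. By the intermediate value theorem, it has a solution with $\phi(\sqrt\ee\,r_0)=-\pi+\omega/m_0+o(\omega)$.

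The resulting eigenfunction is positive. For $\sqrt\ee\,r_0\le z\le z_0$, with $z_0$ a small constant, this follows from the expansion. For $z\ge z_0>\omega$, a decaying solution of $w''=(z^2-\omega^2)w$ has no zero. So this eigenfunction is the ground state. Since $\arg\Gamma(1+i\omega)=-\gamma_{\rm E}\,\omega+O(\omega^3)$, where $\gamma_{\rm E}$ is Euler's constant, \eqref{eq:e} holds with
\[
c_f=4r_0^{-2}\exp(2/m_0-2\gamma_{\rm E}).
\]

After rescaling, the ground state equals $|x|^{-1/2}\mathrm K_{i\omega}(\sqrt{\ee_\eps}\,|x|)$ for $|x|\ge\eps r_0$. The formula $\mathrm K_{i\omega}(z)=\int_0^\infty e^{-z\cosh u}\cos(\omega u)\,du$ shows that $|\mathrm K_{i\omega}|\le\mathrm K_0$ and that $\mathrm K_{i\omega}\to\mathrm K_0$ as $\omega\to0$. As $w$ increases in the interior region, the ground state is bounded by $|x|^{-1/2}\mathrm K_0(\sqrt{\ee_\eps}\,|x|)$ everywhere. Dominated convergence concludes the proof.
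\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:loc}]
Let $d_s=e^{s(\Delta+V)}-e^{s\Delta}$, and let $h\ge0$ be bounded and compactly supported, with $\|h\|_2=1$. Extend $z_s=d_sh$ by zero to $s<0$. Then $z$ solves the heat equation on $\{|x|>2\}$, and $\|z_s\|_2\le2e^R$ for $s\le1$. Interior estimates give $z_s\le Ce^R$ on $\{|x|=3\}$ for $s\le1$. Comparison with the supersolution $Ce^{R+s-|x|}$ gives $z_1\le Ce^{R-|x|}$ on $\{|x|\ge3\}$. Hence $\|\langle x\rangle^2d_1\|\le Ce^R$. The kernel of $d_1$ is symmetric and nonnegative, and $2\langle x\rangle\langle y\rangle\le\langle x\rangle^2+\langle y\rangle^2$. The claim follows.
\end{proof}

\begin{thebibliography}{99}\footnotesize
\bibitem{App} D.~Applebaum. \emph{L\'evy Processes and Stochastic Calculus}, 2nd ed. Cambridge University Press, 2009.
\bibitem{BCT} Q.~Berger, F.~Caravenna and N.~Turchi. Strong disorder for stochastic heat flow and 2D directed polymers. Preprint, 2025.
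\bibitem{BC} Q.~Berger and F.~Cottini. Free energy and phase transition for 2D directed polymers with critical spatial correlations. arXiv:2608.30829.
\bibitem{BN} Q.~Berger and S.~Nakajima. Sharp behavior of the free energy for the two-dimensional directed polymer model. arXiv:2605.30707.
\bibitem{CRW1} J.~Cao, G.~Rang and J.-L.~Wu. Disorder thresholds and free energy of Brownian directed polymers with product and radial spatial correlations. arXiv:2608.29501.
\bibitem{CRW2} J.~Cao, G.~Rang and J.-L.~Wu. Critical stochastic heat flow for planar directed polymers with non-summable spatial correlations. arXiv:2612.28244.
\bibitem{CSZ} F.~Caravenna, R.~Sun and N.~Zygouras. The critical 2d Stochastic Heat Flow. \emph{Invent. Math.} 233 (2023).
\bibitem{Comets} F.~Comets. \emph{Directed Polymers in Random Environments}. Lecture Notes in Math. 2175, Springer, 2017.
\bibitem{CY} F.~Comets and N.~Yoshida. Brownian directed polymers in random environment. \emph{Comm. Math. Phys.} 254 (2005).
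\bibitem{CCD} C.~Cosco, F.~Cottini and A.~Donadini. A central limit theorem for two-dimensional directed polymers with critical spatial correlation. arXiv:2509.16694.
\bibitem{FKS} E.~Fabes, C.~Kenig and R.~Serapioni. The local regularity of solutions of degenerate elliptic equations. \emph{Comm. Partial Differential Equations} 7 (1982).
\bibitem{GWE} N.~Guevara, Y.~Wang and B.~Esry. New class of three-body states. \emph{Phys. Rev. Lett.} 108 (2012).
\bibitem{Gut} C.~Guti\'errez. Harnack's inequality for degenerate Schr\"odinger operators. \emph{Trans. Amer. Math. Soc.} 312 (1989).
\bibitem{HHLT} M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof, A.~Laptev and J.~Tidblom. Many-particle Hardy inequalities. \emph{J. London Math. Soc.} 77 (2008).
\bibitem{JL} S.~Junk and H.~Lacoin. The near-critical behavior for directed polymers in dimensions $d\ge3$. arXiv:2612.34815.
\bibitem{KLSS} D.~Kaplan, J.-W.~Lee, D.~Son and M.~Stephanov. Conformality lost. \emph{Phys. Rev. D} 80 (2009).
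\bibitem{Lac10} H.~Lacoin. New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$. \emph{Comm. Math. Phys.} 294 (2010).
\bibitem{Lac11} H.~Lacoin. Influence of spatial correlation for directed polymers. \emph{Ann. Probab.} 39 (2011).
\bibitem{Lac12} H.~Lacoin. Superdiffusivity for Brownian motion in a Poissonian potential with long range correlation I. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 48 (2012).
\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.
\bibitem{MT} C.~Mueller and R.~Tribe. A singular parabolic Anderson model. \emph{Electron. J. Probab.} 9 (2004).
\bibitem{RS} M.~Reed and B.~Simon. \emph{Methods of Modern Mathematical Physics}, vols.~I and II. Academic Press.
\bibitem{Tsai} L.-C.~Tsai. Stochastic heat flow by moments. arXiv:2410.14657.
\end{thebibliography}
\end{document}
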